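# Reduction types of hyperelliptic curves in every residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the reduction types of hyperelliptic curves of any genus over any complete discretely valued field with algebraically closed residue field. Wild reduction and residue characteristic 2 are included. The types are given by labelled trees subject to three local rules, and every such tree comes from a curve over the given field. It follows that the set of types depends only on the valuation of 2; in genus at least 3 it also determines that valuation. The tree also gives a version of Ogg's formula and the Birch–Swinnerton-Dyer fudge factor.

## 1. Introduction

This paper determines which reduction types occur for hyperelliptic curves. For elliptic curves the answer is the Kodaira–Néron list, in every residue characteristic. Aylward, Cowland Kellock, V. Dokchitser and Lupoian [ACDL] have tabulated the types of genus 2. They describe the curves of each type by cluster pictures, which requires tame reduction and residue characteristic other than 2. They single out the construction of curves of a prescribed type in arbitrary residue characteristic as a difficult problem [ACDL, §1.4]. The general existence theorem of Winters [W] does not help here, because it needs all multiplicities to be prime to the characteristic.

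Let $K$ be a complete discretely valued field with normalised valuation $v$ and algebraically closed residue field $k$ of characteristic $p\ge0$. Put
$$e=v(2)\in\{0,1,2,\dots,\infty\}.$$
The trees in the following theorem are defined in §1.1.

**Theorem 1.1.** *Let $g\ge2$.*

1. *The reduction types of hyperelliptic curves of genus $g$ over $K$ are exactly the types of the ramification trees of genus $g$ and level $e$.*
2. *In particular, this set of types depends only on $g$ and $e$. For $g\ge3$, different values of $e$ give different sets.*
3. *Any tree of a curve $C$ determines $v(\omega_{\min}/\omega^0)$ and $v(\Delta_{\min})-n_C$, where $n_C$ is the conductor exponent, by the formulae of Theorem 4.1.*

The main content is the existence statement in (1) for $p=2$, which is Theorem 3.1.

As with cluster pictures, many trees give the same type. We do not bound the size of the smallest one, and we do not enumerate the types of a particular genus. We make no claim about the potential stable type.

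### 1.1. Ramification trees

A *rational tree* is a finite tree whose vertices $i$ have multiplicities $m_i\ge1$, and which is obtained from one vertex of multiplicity 1 by repeating two moves:

- attach to a vertex $i$ a leaf of multiplicity $m_i$;
- subdivide an edge $ij$ by a vertex of multiplicity $m_i+m_j$.

These moves are blow-ups, so rational trees are the dual graphs of the regular models of $\mathbb P^1_K$. Write $E_i$ for the component of $i$, and $F=\sum m_iE_i$. The numbers $E_i^2$ are determined by $F\cdot E_i=0$.

**Definition 1.2.** Colour the vertices of a rational tree black and white. Give each vertex an integer $\delta_i\ge0$, and each white vertex an integer $\gamma_i\ge-1$. Set
$$D=\sum\delta_iE_i,\qquad \ell_i=\begin{cases}E_i^2/2&i\text{ black},\\ \gamma_i+1&i\text{ white},\end{cases}\qquad h_i=2\ell_i-D\cdot E_i .$$
This is a *ramification tree of level $e$* if the following hold.

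- **(T1)** Either $\delta_i$ is even and at most $2em_i$, or $i$ is black and $\delta_i=2em_i+1$. If $i$ is black, then $\delta_i>0$ and $E_i^2$ is even.
- **(T2)** No two black vertices are adjacent. A white vertex with $\delta_i>0$ has $\gamma_i=0$ and only black neighbours.
- **(T3)** $h_i\ge0$, with equality if $\delta_i$ is odd.

Its *genus* is $\sum m_i\ell_i-1$.

The *fibre* of the tree is the following normal crossings configuration.

| In the tree | In the fibre |
|---|---|
| black vertex | a $\mathbb P^1$ of multiplicity $2m_i$ |
| white vertex, $\gamma_i\ge0$ | a smooth curve of genus $\gamma_i$ and multiplicity $m_i$ |
| white vertex, $\gamma_i=-1$ | two disjoint $\mathbb P^1$s of multiplicity $m_i$ |
| black–white edge | one node |
| white–white edge | two nodes, one on each $\mathbb P^1$ at an end with $\gamma_i=-1$ |

The *type* of the tree is the reduction type obtained from this fibre by blowing down.

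### 1.2. Earlier work and the method

T. Dokchitser [D] classifies the numerically possible reduction types in every genus. For $p\ne2$, models of a given hyperelliptic curve are constructed in [DDMM], [FN] and [M], in the semistable, tame and general cases respectively. The case $e=0$ of Theorem 1.1(1) is a simple application of the classical theory of double covers.

For $p=2$, stable reduction is studied in [FY], [GP] and [Sw]. Henrio [He] and Brezner–Temkin [BT] realise prescribed degeneration data for wild covers of degree $p$. Their theorems concern semistable models over a sufficiently large field, and extending the field changes the reduction type.

Our passage from curves to trees is Horikawa's canonical resolution [Ho]; see [Lie] for characteristic 2. Our local equations are clean in the sense of Kato [K], and our use of exact and logarithmic differentials comes from Hurwitz trees [He].

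The difficulty is to glue these local equations over the given ring. Matching two wild covers requires a change of coordinates, and this changes the equation $\pi=x^m$ of the special fibre, where $\pi$ is a uniformiser. We replace that equation by $\pi=\lambda x^m$ with a new variable $\lambda$. Gluing is then unobstructed and gives a formal threefold. Because the tree is rational, the extra variable extends to a global function, and setting it equal to 1 cuts out the required surface.

Part (3) extends the genus 2 formula of Ueno, Saito and Liu [Liu1]. It follows from Saito's theorem [Sa] by Horikawa's method; compare [OS] for odd $p$.

### 1.3. Examples

**Example 1.3 (Cusps).** Label vertices by $(m_i,\delta_i)$, and take every $\gamma_i=0$. Join a white vertex $(1,2)$ to $g$ black vertices $(3,4)$. To each of these attach a white leaf $(3,2)$ and a white vertex $(2,2)$, and to the latter attach a black leaf $(1,2)$.

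Then $h_i=2g+2$ at the centre and $h_i=0$ elsewhere. This is a tree of genus $g$ and of every level $e\ge1$. Its fibre blows down to a rational curve with $g$ ordinary cusps. For $p\ne2$ such a fibre would be $y^2=\bar f(x)$ with $g$ triple roots, which is impossible when $g\ge3$.

**Example 1.4 (Elliptic tails).** Let $l\ge1$, and take all multiplicities equal to 1. To a white vertex with $\delta=2l$ attach $g$ chains. Each chain has $2l$ vertices, alternately black and white, with labels
$$2l,\ 2l-2,\ 2l-2,\ \dots,\ 2,\ 2,\ 0 .$$
Put $\gamma=1$ at the end of each chain, and $\gamma=0$ at the other white vertices.

Then $h_i=2$ at the centre and at the ends, and $h_i=0$ elsewhere. This is a tree of genus $g$ and of every level $e\ge l$. For $g\ge 3$ its type $\Gamma_{g,l}$ is reduced, and consists of a $\mathbb P^1$ joined to $g$ elliptic curves by chains of $l-1$ rational curves.

### 1.4. Outline of the paper

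In §2 we attach trees to curves, and in §3 we construct a curve from each tree. In §4 we compute discriminants and volume forms. In §5 we finish the proof of Theorem 1.1.

### 1.5. Notation and conventions

We write $R$ for the valuation ring of $K$ and $\pi$ for a uniformiser. A hyperelliptic curve is a smooth, geometrically connected double cover of $\mathbb P^1_K$ of genus $g\ge2$. We abbreviate strict normal crossings to *snc*.

The *reduction type* is the dual graph, with multiplicities and genera, of the minimal regular normal crossings model. It determines the type of the minimal regular model ([ACDL, §2], [Sc]), so Theorem 1.1(1) classifies those types too.

We write $\omega^0$ for the Néron exterior form of the Jacobian. The symbols $\Delta_{\min}$ and $\omega_{\min}$ denote the discriminant and the standard exterior form of a minimal Weierstrass equation (see §4).

## 2. From curves to trees

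Let $Y$ be a regular model of $\mathbb P^1_K$, and let $\rho:X\to Y$ be finite, flat of degree 2 and generically étale. Put $L=(\rho_*\mathcal O_X/\mathcal O_Y)^{-1}$. Locally $X$ is given by $z^2+\alpha z+\beta=0$. The discriminant $\alpha^2-4\beta$ is a section of $L^2$. Write its divisor as $\sum\delta_iE_i+H$, with $H$ horizontal.

**Definition 2.1.** The cover $\rho$ is *good* if

- $X$ is regular with snc special fibre;
- the reduced preimage of every $E_i$ is smooth;
- $H$ avoids the nodes of $Y_k$.

For a good cover, call $i$ *black* if $\rho^*E_i=2\tilde E_i$ for a curve $\tilde E_i$. Otherwise call it *white*, and let $\gamma_i$ be the arithmetic genus of $\rho^*E_i$.

**Proposition 2.2.** *Every hyperelliptic curve $C\to\mathbb P^1_K$ extends to a good cover.*

*Proof.* Blow up $\mathbb P^1_R$ until the union $S$ of the special fibre and the closure of the branch locus is snc. This persists under further blow-ups. Let $X$ be the normalisation of the resulting model $Y$ in $C$. It is flat over $Y$.

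Suppose that $X$ is singular at a point $P$ over $Q$. We may take $\alpha\in\mathfrak m_Q$ and $\beta\in\mathfrak m_Q^2$, so $\mathfrak m_P$ is integral over $\mathfrak m_Q\mathcal O_X$. Hence the normalised blow-up of $P$ is the normalisation of $\mathrm{Bl}_QY$ in $C$. Repeated normalised blow-ups of singular points resolve an excellent surface [Lip]. So we can make $X$ regular by blowing up $Y$.

If $\rho^{-1}(S)$ is not snc at some points, blow up their images and make $X$ regular again. The new surface dominates the blow-up of the old one at those points. By embedded resolution, $\rho^{-1}(S)$ is snc after finitely many rounds.

It remains to exclude two components over the same $E_i$ that meet. Such an $E_i$ is unbranched, while their common point is ramified. By purity, another component of $S$ passes through the image of that point. Then $\rho^{-1}(S)$ has three branches there, a contradiction. ∎

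**Proposition 2.3.** *The data of a good cover form a ramification tree of level $e$. Its fibre is $X_k$, and its genus is the arithmetic genus of $X_K$.*

*Proof.* **(T1).** Work at the generic point of $E_i$, where 2 has order $em_i$. If $i$ is black, the equation can be taken Eisenstein, so
$$\delta_i=\min(2\operatorname{ord}\alpha,\ 2em_i+1)>0.$$
Moreover $\tilde E_i\cong E_i$, and $\tilde E_i^2=E_i^2/2$ is an integer.

If $i$ is white and $\delta_i>0$, the residue extension is inseparable. Then $\operatorname{ord}\alpha>0$ and $\bar\beta$ is not a square, so $\delta_i=\min(2\operatorname{ord}\alpha,\,2em_i)$. The preimage of $E_i$ is smooth and purely inseparable over $\mathbb P^1$, so $\gamma_i=0$.

**(T2).** For adjacent vertices we have $\rho^*E_i\cdot\rho^*E_j=2$. So they are not both black, and if one is black there is one node above $E_i\cap E_j$. If both are white, normal crossings forces two points above $E_i\cap E_j$. The cover is then étale there, so $\delta_i=\delta_j=0$. This also identifies $X_k$ with the fibre of the tree.

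**(T3).** We have $\chi(\mathcal O_{\rho^*E_i})=2-L\cdot E_i$. The left side is $1-\gamma_i$ for white $i$ and $2-\tilde E_i^2$ for black $i$. Thus $L\cdot E_i=\ell_i$, and $h_i=H\cdot E_i\ge0$.

Suppose that $\delta_i$ is odd. At a point of $E_i=\{x=0\}$ that is not a node, choose $z$ vanishing on $\tilde E_i$. Then $\beta$ is a unit times $x$, by regularity, and $x^{em_i+1}$ divides $\alpha$. The discriminant is therefore a unit times $x^{\delta_i}$. Since $H$ avoids the nodes, $h_i=0$.

Finally, $p_a(X_K)+1=L\cdot F=\sum m_i\ell_i$. ∎

## 3. From trees to curves

**Theorem 3.1.** *Every ramification tree of level $e$ and genus $g\ge2$ is the tree of a good cover whose generic fibre is a hyperelliptic curve over $K$.*

We first dispose of the smoothness of the generic fibre.

**Lemma 3.2.** *It suffices to find a good cover with the given tree.*

*Proof.* The generic fibre has an equation $y^2+q(x)y=f(x)$, with $\deg q\le g+1$ and $\deg f\le2g+2$. Smooth equations form a non-empty Zariski open set, so there are smooth ones arbitrarily close to $(q,f)$.

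Keep the sheaf $\rho_*\mathcal O_X$ and change its multiplication to that of a nearby smooth equation. On a finite affine cover of $Y$, the coefficients $\alpha,\beta$ change by multiples of an arbitrarily large power of $\pi$. This preserves regularity, the special fibre, the $\delta_i$ and the points where $H$ meets $Y_k$. ∎

### 3.1. The case $p\ne2$

Here $\delta_i$ is 1 for black $i$ and 0 for white $i$. Take a model $Y$ with the given rational tree. Let $H$ be a disjoint union of regular horizontal curves, $h_i$ of which meet $E_i$ transversally away from the nodes. By (T2) and (T3), the divisor $D+H$ is regular, and it has degree $2\ell_i$ on $E_i$.

As $Y$ is an iterated blow-up of $\mathbb P^1_R$, the degrees on the $E_i$ identify $\operatorname{Pic}Y$ with $\bigoplus_i\mathbb Z$. So $\mathcal O(D+H)$ is a square. The double cover branched along $D+H$ is good and has the given tree.

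For the rest of §3 we assume $p=2$.

### 3.2. Numerical preliminaries

Put $\epsilon_i=1$ for black $i$ and $\epsilon_i=0$ for white $i$. Set
$$\theta=4,\quad n_i=2em_i-\delta_i+\epsilon_i\quad(e<\infty),\qquad\qquad\theta=1,\quad n_i=-\delta_i+\epsilon_i\quad(e=\infty).$$
Call $i$ *Kummer* if $e<\infty$ and $n_i=0$. If $i$ is not Kummer, then $\delta_i$ is even and $n_i\equiv\epsilon_i\bmod2$; moreover $n_i>0$ when $e<\infty$.

If $i$ is black and Kummer, then $h_i=0$. This says that $\sum\delta_j=2e\sum m_j$, summed over the neighbours of $i$. By (T1), *all neighbours of a black Kummer vertex are Kummer*. It follows that $h_i$ is even at every vertex that is not Kummer.

We record $h_i$ by attaching *legs* $j$ to $i$, each with $m_j=0$.

| vertex $i$ | number of legs | $\epsilon_j$ | $n_j$ | $\delta_j$ |
|---|---|---|---|---|
| white, Kummer | $h_i$ | 1 | 0 | 1 |
| white, not Kummer | $h_i/2$ | 1 | $-1$ | 2 |
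| black, not Kummer | $h_i/2$ | 0 | $-2$ | 2 |

Legs in the first row are also called Kummer. Let $J(i)$ be the set of neighbours and legs of $i$; it is non-empty. Put $\kappa_j=-E_i^2$ for one $j\in J(i)$, and $\kappa_j=0$ for the others. Substituting the definitions gives
$$\sum_{j\in J(i)}(m_j-\kappa_jm_i)=0,\qquad \sum_{j\in J(i)}(n_j-\epsilon_j-\kappa_jn_i)=\begin{cases}0&i\text{ black},\\-2\ell_i&i\text{ white}.\end{cases}\tag{1}$$

For $j\in J(i)$ we define exponents $(a,b)$, and an equation $[\varphi]$ depending on a function $\varphi$.

- If $i$ and $j$ are both Kummer, then $(a,b)=(\epsilon_i,\epsilon_j)$ and $[\varphi]$ is $z^2=\varphi$.
- Otherwise $(a,b)=(n_i,n_j)$ and $[\varphi]$ is $Z^2+Z=\varphi/\theta$.

For $e<\infty$ the second equation is $(2Z+1)^2=1+\varphi$. By (T2) and the table:

(P) *If $i$ is black, then $a$ is odd. If $i$ is white and $\delta_i>0$, then $\epsilon_j=1$ and $b$ is odd.*

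### 3.3. Covers along the components

Given distinct points $Q_j\in E_i=\mathbb P^1_k$ for $j\in J(i)$, let $V_i$ be their complement. Let $A_i$ be the coordinate ring of the complement in $\mathbb P^1_R$ of sections lifting these points. Put
$$B_i=A_i[\lambda^{\pm1}][[x]]/(\pi-\lambda x^{m_i}),\qquad \mathcal V_i=\operatorname{Spf}B_i .$$
The divisor $x=0$ is $V_i\times\mathbb G_m$. A *cover* will mean a quadratic étale algebra over $B_i[1/x]$. To *shrink* is to restrict to the open formal subscheme over $V'\times\mathbb G_m$, for a dense open $V'\subset V_i$. A tilde denotes a lift of a function on $E_i$.

**Lemma 3.3.** *There are points $Q_j$ and a cover of $\mathcal V_i$ with the following property. For each $j\in J(i)$, after shrinking, the cover is $[x_j^ay_j^bu_j]$, where*

- *$y_j$ lifts a degree one function on $E_i$ vanishing at $Q_j$;*
- *$x_j=c\,x\,y_j^{-\kappa_j}$ for some $c\in R^\times$;*
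- *$u_j\equiv U_{ij}(y_j)\bmod x$, for some $U_{ij}\in k(y)$ with $U_{ij}(0)=1$.*

*Proof.* It is enough to write the cover as $[x^a\tilde r_j]$, where $r_j\in k(E_i)$ has order $b-\kappa_ja$ at $Q_j$. This gives everything except $U_{ij}(0)=1$. If $(a,b)\ne(0,0)$, we achieve that by rescaling $x_j$ or $y_j$. If $(a,b)=(0,0)$, then $e=\infty$ and $\delta_i=\delta_j=0$, and we add a constant to $Z$ instead.

There are four cases.

**(A) $i$ is black and Kummer.** Take the cover $z^2=x$. Every $\kappa_j$ is even by (T1), so we may take $r_j=y_j^{-\kappa_j}$.

**(B) $i$ is black and not Kummer, or $\delta_i=0$.** By (1), the sum $\sum_j(n_j-\kappa_jn_i)$ is 0 if $i$ is black. If $\delta_i=0$ it equals $\sum_j\epsilon_j-2\ell_i$, which is at most 0 because $2\ell_i=\sum_j\delta_j$.

So there is a function $r$, regular on $V_i$, with order $n_j-\kappa_jn_i$ at every $Q_j$. It is a unit on $V_i$ if $i$ is black. Take the cover $Z^2+Z=x^{n_i}\tilde r/\theta$, and $r_j=r$.

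**(C) $i$ is white and not Kummer, and $\delta_i>0$.** The integers $n_j-1-\kappa_jn_i$ are even by (P), and have sum $-2$ by (1). Let $\tau$ be a coordinate on $E_i$ with its pole at one of the $Q_j$. There is then a unit $G$ on $V_i$ such that $G^2d\tau$ has these orders at the $Q_j$. Take $r=G^2\tau$ and the cover $Z^2+Z=x^{n_i}\tilde r/\theta$.

Put $r_j=G^2(\tau-\tau(Q_j))$, or $r_j=r$ if $Q_j$ is the pole. This has the required order, and $r_j-r=s^2$ for some $s\in k(E_i)$. Write $\varphi=x^{n_i}\tilde r$ and $t=x^{n_i/2}\tilde s$. The cover is unchanged if we replace $\varphi$ by $\varphi'$, where
$$\varphi'=\varphi+t^2+t\quad(e=\infty),\qquad 1+\varphi'=(1+\varphi)(1+t)^2\quad(e<\infty).$$
We have $n_i<0$ in the first case and $0<n_i<2em_i$ in the second. In both cases $\varphi'\equiv\varphi+t^2\bmod x^{n_i+1}$, as required.

**(D) $i$ is white and Kummer.** For the $j$ that are not Kummer, choose distinct points $\tau=\tau_j$ in $\mathbb A^1$. Let
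$$G=\prod(\tau-\tau_j)^{(n_j-1)/2},$$
and write its degree as $d-1$. By (1), exactly $2d$ of the $j$ are Kummer.

Choose a polynomial $S$ of degree $d$ such that $u=S^2+\tau G^2$ vanishes at no $\tau_j$. Since $u'=G^2$, the $2d$ roots of $u$ are distinct. Take them as the remaining $Q_j$, and let $\tau_0$ be one of them. Then $r=u/(\tau-\tau_0)^{2d}$ is a unit on $V_i$, and $dr/r=G^2d\tau/u$ has no zero on $V_i$. Take the cover $z^2=\tilde r$.

For Kummer $j$ take $r_j=u$. For any other $j$, write $u=S_j^2+(\tau-\tau_j)G^2$, where $S_j(\tau_j)\ne0$. Up to a square, $r$ is $1+r_j$ with $r_j=(\tau-\tau_j)G^2/S_j^2$. This has order $n_j$ at $Q_j$. ∎

### 3.4. Gluing

For each edge or leg $ij$, let $\mathcal U_{ij}$ be the $\pi$-adic completion of
$$\operatorname{Spec}R[\mathsf x,\mathsf y,\mu^{\pm1}]/(\pi-\mu\,\mathsf x^{m_i}\mathsf y^{m_j}).$$
Its reduced special fibre is the product of $\mathbb G_m$ with the curve $\mathsf{xy}=0$ for an edge, or $\mathsf x=0$ for a leg. We shrink this curve around the origin as needed.

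Lift $U_{ij}$ to a quotient $\tilde U_{ij}$ of polynomials over $R$ with constant term 1. Put
$$U=\tilde U_{ij}(\mathsf y)+\tilde U_{ji}(\mathsf x)-1\quad\text{for an edge},\qquad U=\tilde U_{ij}(\mathsf y)\quad\text{for a leg}.$$
Equip $\mathcal U_{ij}$ with the equation $[\mathsf x^a\mathsf y^bU]$. For an edge, these data are symmetric in $i$ and $j$.

**Lemma 3.4.** *After shrinking, the part $\mathsf y\ne0$ of $\mathcal U_{ij}$ is isomorphic over $R$ to an open part of $\mathcal V_i$, compatibly with the covers. The isomorphism satisfies $\mathsf x\equiv x_j\bmod x^2$ and $\mathsf y\equiv y_j\bmod x$.*

*Proof.* Suppose first that $\delta_i>0$. We solve
$$x'^a\,y'^b\,U(x',y')=x_j^a\,y_j^b\,u_j$$
by Hensel's lemma, using (P).

- If $i$ is black, take $y'=y_j$ and $x'=x_j(1+\xi)$. The equation becomes $(1+\xi)^aU(x',y_j)=u_j$. Modulo $x$ it has the root $\xi=0$, which is simple because $a$ is odd.
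- If $i$ is white, take $x'=x_j$ and cancel $x_j^a$. Modulo $x$ the equation has the root $y'=y_j$. Since $b$ is odd, $y^bU_{ij}(y)$ has non-zero derivative, so this root is simple after shrinking.

If $\delta_i=0$, take $x'=x_j$ and $y'=y_j$. The two equations then define finite étale algebras, even without inverting $x$. They agree modulo $x$, so they are isomorphic.

Now send $\mathsf x\mapsto x'$, $\mathsf y\mapsto y'$ and $\mu\mapsto\pi/(x'^{m_i}y'^{m_j})$. This is a map of $R$-algebras, and
$$\mu\equiv c^{-m_i}\lambda\,y_j^{\kappa_jm_i-m_j}\bmod x.\tag{2}$$
So the map is an isomorphism modulo $x$. Both rings are $x$-adically complete and have no $x$-torsion, so it is an isomorphism. ∎

Glue all the $\mathcal U_{ij}$ to the disjoint union of the $\mathcal V_i$. Each chart adds the fibre over one missing point of the curve, so there is no cocycle condition. We obtain a formal scheme $\mathcal Z$ over $R$.

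Let $T$ be the nodal curve formed by the $E_i$. By (2), the reduced special fibre of $\mathcal Z$ is a $\mathbb G_m$-torsor over $T$. By (1) it has degree 0 on every component. As $T$ is a tree of rational curves, the torsor is $T\times\mathbb G_m$. Let $\bar\Lambda$ be the coordinate on $\mathbb G_m$.

Each $\mathcal D_i=E_i\times\mathbb G_m$ is a Cartier divisor on $\mathcal Z$, and $\operatorname{div}\pi=\sum m_i\mathcal D_i$. The generator $x$ of the conormal bundle of $\mathcal D_i$ has order $\kappa_j$ at $Q_j$, so the normal bundle has degree $E_i^2$. Thus $\mathcal O(\mathcal D_j)$ has degree $E_j\cdot E_i$ on $E_i$, for all vertices $i,j$.

### 3.5. Cutting out the surface

**Lemma 3.5.** *The function $\bar\Lambda$ lifts to a global function $\Lambda$ on $\mathcal Z$.*

*Proof.* We use a computation sequence, as in Laufer [La]. Let $A$ be a cycle with $\sum E_i\le A\le F$ and $A\ne F$. Some $m_i$ equals 1, so $A$ is not proportional to $F$. Since $A\cdot F=0$, there is an $i$ with $A\cdot E_i>0$. Then $(F-A)\cdot E_i<0$, so $A+E_i\le F$. Repeating this step takes us from $\sum E_i$ to $F$.

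Compute Euler characteristics on any model of $\mathbb P^1_K$ with the given rational tree. Each step changes $\chi(\mathcal O_A)$ by $1-A\cdot E_i\le0$, and $\chi=1$ at both ends. Hence $A\cdot E_i=1$ at every step.

The corresponding subschemes of $\mathcal Z$ therefore differ at each step by a line bundle of degree $-1$ on $\mathbb P^1\times\mathbb G_m$. Such a bundle has no cohomology. So
$$H^0(\mathcal O_{\mathcal Z}/\pi)=k[\bar\Lambda^{\pm1}],\qquad H^1(\mathcal O_{\mathcal Z}/\pi)=0.$$
It follows that $\bar\Lambda$ lifts successively modulo every power of $\pi$. ∎

*Proof of Theorem 3.1 for $p=2$.* **The surface $Y$.** Let $\mathcal Y\subset\mathcal Z$ be given by $\Lambda=1$. At a closed point of $\mathcal Y$, the three-dimensional local ring of $\mathcal Z$ is regular. Its maximal ideal is generated by $\mathsf x,\mathsf y,\Lambda-1$ at a point $Q_j$. Elsewhere it is generated by $x$, a parameter on $V_i$, and $\Lambda-1$.

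So $\mathcal Y$ is regular and flat over $R$, with snc special fibre $\sum m_iE_i$. It is a proper formal curve, so by Grothendieck's existence theorem it is the completion of a projective scheme $Y$. Undoing the moves that built the rational tree contracts $Y$ to $\mathbb P^1_R$. Thus $Y$ is a regular model of $\mathbb P^1_K$.

**The cover over $V_i$.** Restrict the equations to $\mathcal Y$, and in cases (B) and (C) put $z=x^{\delta_i/2}Z$.

- If $\delta_i=0$, we get an étale cover.
- If $i$ is black, we get $z^2+\alpha z=(\text{unit})\,x$ with $x\mid\alpha$.
- In cases (C) and (D), we get an integral equation that reduces modulo $x$ to $z^2=r\cdot(\text{unit})^2$. Here $dr$ has no zero on $V_i$.

In each case the cover is regular and has smooth reduced special fibre.

**The cover near $Q_j$.** If $i$ and $j$ are both Kummer, put $\alpha=0$. Otherwise put $\alpha=\mathsf x^{\delta_i/2}\mathsf y^{\delta_j/2}$ and $z=\alpha Z$. The equation becomes
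$$z^2+\alpha z=(\text{unit})\,\mathsf x^{\epsilon_i}\mathsf y^{\epsilon_j}.\tag{3}$$
If $\epsilon_i=\epsilon_j=0$, then $\alpha=1$ and (3) is étale.

Otherwise exactly one of $\mathsf x,\mathsf y$ appears on the right, and it divides $\alpha$. Near the point above $Q_j$, this variable is a unit times $z^2$. So $z$ and the other variable are regular parameters there. The special fibre is snc, and the reduced preimage of each component is smooth.

**The global cover.** After shrinking the $\mathcal U_{ij}$, all these finite algebras are regular. On overlaps they agree after inverting $\pi$, by Lemma 3.4. Being normal, they agree. They therefore glue, and algebraise to a double cover $X\to Y$.

The discriminant of (3) is $4\varphi$ if $i$ and $j$ are both Kummer, where $\varphi=\mathsf x^a\mathsf y^bU$. Otherwise it is $\alpha^2(1+\varphi)$ if $e<\infty$, and $\alpha^2$ if $e=\infty$. In every case it has order $\delta_i$ along $E_i$. At a node it is a unit times $\mathsf x^{\delta_i}\mathsf y^{\delta_j}$; in the second case this holds because $\varphi$ vanishes at the node. So the cover is good, with the given colours and labels $\delta_i$.

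It remains to check the genera. A white vertex with $\delta_i>0$ has genus 0 by Proposition 2.3. If $\delta_i=0$, the cover of $E_i$ is étale over $V_i$, and by (3) it has discriminant exponent $\delta_j$ at $Q_j$. These exponents sum to $2\ell_i$, so its arithmetic genus is $\ell_i-1=\gamma_i$. Lemma 3.2 completes the proof. ∎

## 4. Conductors, discriminants and volume forms

A Weierstrass equation $y^2+q(x)y=f(x)$ has discriminant and exterior form
$$\Delta=2^{-4(g+1)}\operatorname{disc}(q^2+4f),\qquad\omega=\bigwedge_{s=0}^{g-1}\frac{x^s\,dx}{2y+q}.$$
Here $q^2+4f$ is viewed as a binary form of degree $2g+2$. The polynomial $\Delta$ has integer coefficients and detects smoothness in every characteristic. The product $\Delta^g\omega^{\otimes(8g+4)}$ is independent of the equation [Liu2].

Let $X\to Y$ be a good cover with generic fibre $C$, and let $w$ be a vertex with $m_w=1$. Since $\omega_Y\cdot F=-2$, a reducible $Y_k$ contains a $(-1)$-curve other than $E_w$. So all the other components can be contracted, giving $Y\to P_w\cong\mathbb P^1_R$. The normalisation $W$ of $P_w$ in $C$ has an integral Weierstrass equation. Write $\Delta_w$ and $\omega_w$ for its invariants.

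Let $A$ and $M$ be the unique combinations of the $E_i$ with $i\ne w$ such that
$$A\cdot E_i=-\ell_i,\qquad M\cdot E_i=-2-E_i^2\qquad(i\ne w).$$
Put $c_w=-\tfrac12A\cdot(A-M)$ and $d_w=-(A-M)^2$. Let $N$ be the number of components of $X_k$. All three numbers depend only on the tree and on $w$.

**Theorem 4.1.** *We have*
$$v(\omega_w/\omega^0)=-c_w,\qquad v(\Delta_w)=n_C+N-1+12c_w-2d_w.$$
*If $w$ minimises $c_w$, then $W$ is a minimal Weierstrass model.*

*Proof.* On $Y$ we have $L=\mathcal O(g+1)(-A)$ and $\omega_Y=\mathcal O(-2)(M)$, where $\mathcal O(1)$ is pulled back from $P_w$.

**The volume form.** By Riemann–Roch, $\chi(\mathcal O_A(A))=-c_w$. So $\det H^1(X,\mathcal O)=\pi^{-c_w}\det H^1(W,\mathcal O)$. The kernel and cokernel of the map from $H^1(X,\mathcal O)$ to the Lie algebra of the Néron model have the same length [LLR, Thm. 3.1]. Dualising gives the first formula.

**The discriminant.** For a local complete intersection model $X'$ of $C$, let $\partial(X')$ be the order of the Deligne isomorphism $\langle\omega,\omega\rangle\to(\det R\Gamma(\omega))^{\otimes12}$, which is defined on the generic fibre. For regular $X$, Saito's theorem [Sa, Thm. 1] states that
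$$\partial(X)=\chi(X_k)-\chi(C_{\bar K})+\operatorname{Sw}H^1(C_{\bar K}).$$
This equals $n_C+N-1$, because the $\ell$-adic $H^1$ of $X_k$ is the inertia-invariant part of that of $C_{\bar K}$.

Next, $\partial(W)=v(\Delta_w)$. Indeed, on the affine space of all Weierstrass equations over $\mathbb Z$, the Deligne isomorphism is a unit where $\Delta\ne0$. The polynomial $\Delta$ is irreducible over $\mathbb Q$, and it is primitive because smooth equations exist in every characteristic. So this unit is $\pm\Delta^s$. Saito's theorem for a regular model with one node gives $s=1$.

Finally, $\omega_X=\rho^*(\omega_Y\otimes L)$ is the pull-back of $\omega_W$ twisted by $\rho^*(M-A)$. This divisor is exceptional over $W$ and has self-intersection $-2d_w$. Hence $\partial(X)=\partial(W)-12c_w+2d_w$, which is the second formula.

**Minimality.** A minimal Weierstrass model is the normalisation of some smooth model $P$ of $\mathbb P^1_K$. By the invariance of $\Delta^g\omega^{\otimes(8g+4)}$, minimising $v(\Delta)$ is the same as maximising $v(\omega/\omega^0)$.

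Suppose that $P$ is none of the $P_w$. Its special fibre has multiplicity 1, so it is centred at a smooth point $Q$ of $Y_k$, lying on some $E_w$ with $m_w=1$. Choose the coordinate $x$ on $P_w$ so that $x/\pi^r$ is a coordinate on $P$, with $r\ge1$.

The form $\eta=dx/(2y+q)$ generates the dualising sheaf above $Q$, where $W=X$ is regular. So $\eta$ has no pole along the components over $P_k$. The corresponding generator for $P$ is therefore a unit times $\pi^{-t}\eta$, with $t\ge0$. The exterior form of $P$ is a unit times $\pi^{-gt-rg(g-1)/2}\omega_w$, so $P$ is not minimal. ∎

**Example 4.2.** Take the chain white–black–white, with all $m_i=1$. Put $\gamma=1$ and $\delta=0$ at both ends. Give the black vertex $\delta=1$ if $e=0$, and $\delta=2$ otherwise. The type is $\mathrm I_0$-$\mathrm I_0$-1, and $N=3$.

At an end vertex $c_w=d_w=1$, while at the middle vertex $c_w=2$. So $v(\omega_{\min}/\omega^0)=-1$ and $v(\Delta_{\min})=12$ for every $p$. For $p\ne2$ this agrees with [ACDL, Table 5].

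## 5. Proof of Theorem 1.1

Part (1) follows from Propositions 2.2 and 2.3 and Theorem 3.1. Part (3) is Theorem 4.1. The first assertion of (2) follows from (1), and the second from the next proposition.

**Proposition 5.1.** *For $g\ge3$ and $l\ge1$, a hyperelliptic curve of type $\Gamma_{g,l}$ exists over $K$ if and only if $l\le e$.*

*Proof.* If $l\le e$, apply Theorem 3.1 to Example 1.4.

Conversely, let $\sigma$ be the hyperelliptic involution on a regular model of this type. It acts as $-1$ on the Jacobian. So it preserves each elliptic component, and hence every component and every node. It fixes $g\ge3$ points of the central $\mathbb P^1$, which we call $\Gamma_0$, so it acts trivially on $\Gamma_0$.

For a component $\Gamma$ put
$$s(\Gamma)=\min_{\phi\in K(C)^\times}\operatorname{ord}_\Gamma(\sigma\phi/\phi-1)\ \ge0.$$
As $\Gamma$ has multiplicity 1, we have $s(\Gamma)>0$ exactly when $\sigma$ is trivial on $\Gamma$. Also $s(\Gamma)\le e$; for finite $e$, take $\phi$ with $\sigma\phi=-\phi$. Applying this to $\Gamma_0$ shows that $p=2$. In characteristic 2 an involution of $\mathbb P^1$ with two fixed points is trivial, so $s>0$ on every rational component.

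Let $\Gamma$ be rational and write $s=s(\Gamma)$. The map $\phi\mapsto(\sigma\phi-\phi)/\pi^s$ induces a non-zero vector field on $\Gamma$, regular away from the nodes.

Consider a node $xy=\pi$, with $\Gamma=\{x=0\}$ and $\Gamma'=\{y=0\}$. The function $\sigma y/y-1$ is divisible by $x^sy^{s(\Gamma')}$. So the vector field has order at least $1+s(\Gamma')-s$ there. A vector field on $\mathbb P^1$ has degree 2, so summing over the neighbours of $\Gamma$ gives
$$\sum_{\Gamma'}\bigl(1+s(\Gamma')-s(\Gamma)\bigr)\le2.$$

For $\Gamma=\Gamma_0$, this shows that $s$ drops by at least 1 towards some neighbour. Along that chain it shows that $s$ is concave, so $s$ drops at each of the $l$ nodes. Hence $l\le s(\Gamma_0)\le e$. ∎
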